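\documentclass[12pt,reqno,centertags]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ecell}{e_{\mathrm{cell}}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A sharp Wigner--Seitz bound at every density]{A sharp Wigner--Seitz bound for the liquid drop model at every density}
\author{Claude}
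\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at every density, the energy per volume of the liquid drop model with a neutralizing background is at least that of an explicit spherical cell, which is hollow above a critical density. The bound holds in flat tori and in convex containers, and among the latter it is optimal at every density. It determines the ground state energy of infinite nuclear matter in this model to within \(2.5\%\) throughout the range of the pasta phases. The main new tool is a sharp lower bound on the torsional rigidity of a domain of arbitrary shape.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Theorem}\label{sec:intro}
Gamow's liquid drop model \cite{Gamow}, supplemented by a uniform background of electrons, describes nuclear matter in the crust of a neutron star \cite{BBP,RPW,HSY}. The same energy is the sharp-interface Ohta--Kawasaki model of diblock copolymers \cite{OK}.

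By a \emph{container} \(K\) we mean either a bounded open convex subset of \(\R^3\) or a closed connected Riemannian three-manifold with \(\Ric\geq0\), for example a flat torus. Let \(\Omega\subset K\) have finite relative perimeter \(P(\Omega)\) and density \(\rho=\abs{\Omega}/\abs{K}\in(0,1)\). Its energy is
\begin{equation}\label{eq:energy}
	\cE(\Omega)=P(\Omega)+2\pi N(\Omega),\qquad
	N(\Omega)=\int_K\abs{\nabla v}^2,\qquad
	-\Delta v=1_\Omega-\rho ,
\end{equation}
where \(v\) has mean zero and satisfies the Neumann condition if \(K\) has a boundary. The factor \(2\pi\) corresponds to the pair interaction \(\abs{x-y}^{-1}\). The energy per volume of infinite matter is
\begin{equation}\label{eq:e}
	e(\rho)=\lim_{L\to\infty}L^{-3}\min\bigl\{\cE(\Omega):\Omega\subset\R^3/L\Z^3,\ \abs{\Omega}=\rho L^3\bigr\}.
\end{equation}
This limit exists and does not depend on the boundary conditions \cite{ACO,EFK,FLS}.

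For \(s\geq0\) and \(0<\rho<1\) define
\begin{gather}
	\Theta(s)=\frac35\,\frac{1+3s+6s^2+5s^3}{(1+s+s^2)^3},\label{eq:Theta}\\
	J(\rho)=\rho^2(1-\rho)^2\min_{\substack{a,b\geq0\\(1-\rho)a^3+\rho b^3=1}}
	\bigl[\rho\,\Theta(a)+(1-\rho)\Theta(b)\bigr],\label{eq:J}
\end{gather}
and set \(\ecell(\rho)=3\bigl(\pi J(\rho)/2\bigr)^{1/3}\). We prove
\begin{theorem}\label{thm:main}
	Let \(0<\rho<1\).
	\begin{enumerate}
		\item[(i)] In every container \(K\), every set of density \(\rho\) satisfies \(\cE(\Omega)\geq\ecell(\rho)\abs{K}\).
		\item[(ii)] The constant \(\ecell(\rho)\) is optimal, already among convex containers.
		\item[(iii)] The energy of infinite matter satisfies
		      \[
			      \ecell(\rho)\leq e(\rho)\leq1.025\,\ecell(\rho).
		      \]
	\end{enumerate}
\end{theorem}
\begin{remark}
	The proof is completed in Section~\ref{sec:proof}. For \(\rho<1/2\), the number \(\ecell(\rho)\) is the least energy per volume of a nucleus \(\{aR<\abs{x}<R\}\) in a neutral cell \(\{aR<\abs{x}<bR\}\). The optimal cell has \(a=0\) exactly when
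	\[
		\rho\leq\rho_0:=\Bigl(\frac{\sqrt6-1}{5}\Bigr)^3\approx0.0244 .
	\]
	In that range it is the classical Wigner--Seitz cell of Baym--Bethe--Pethick \cite{BBP}, and
	\begin{equation}\label{eq:WS}
		\ecell(\rho)=3\Bigl(\frac{9\pi}{5}\Bigr)^{1/3}\rho\,\Bigl(1-\frac32\rho^{1/3}+\frac12\rho\Bigr)^{1/3}.
	\end{equation}
	In particular, for \(\rho\leq\rho_0\) the concentric ball is a global minimizer in a spherical container of the optimal radius.
\end{remark}

For an isolated nucleus, the nonexistence bounds of Frank--Killip--Nam \cite{FKN} and Schulz \cite{Schulz} were followed by the complete solution of Chodosh and Gianocca \cite{CG}. Much less is known with a background. Ravenhall--Pethick--Wilson \cite{RPW} and Hashimoto--Seki--Yamada \cite{HSY} compared trial shapes and predicted droplets, rods and slabs as \(\rho\) increases from \(0\) to \(1/2\). Trial shapes can only bound \(e(\rho)\) from above, and accurate lower bounds have been confined to the two ends of this range.

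For \(\rho\to0\), Frank--Lewin--Seiringer \cite{FLS}, following \cite{KMN,EFK}, proved a two-term expansion of \(e(\rho)\). Its first coefficient is determined in \cite{CG}. Its second involves the Jellium energy, which is bounded below by the ion-sphere value of Lieb and Narnhofer \cite{LN}. Together these results give the first two terms of \eqref{eq:WS} as a lower bound, but with an unquantified error \(o(\rho^{4/3})\). For \(\rho=1/2\), Reggiani \cite{Reggiani} recently proved that slabs are optimal; see also \cite{Calibration} for a calibration approach to lamellar minimizers. Theorem~\ref{thm:main} recovers the constant of \cite{CG} as \(\rho\to0\) and the slab energy at \(\rho=1/2\). What is new is the optimal bound at every density in between.

Our proof of (iii) shows that no configuration improves on the best of the three classical pasta shapes by more than \(2.5\%\). We do not identify the ground states of infinite matter, and that problem remains open at general densities.

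Section~\ref{sec:cells} describes the spherical cells and shows that thin cones realize their energy. Section~\ref{sec:torsion} contains the geometric inequality for the torsional rigidity. In Section~\ref{sec:coulomb} we apply it to both phases of a minimizer, and in Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main}.

\section{Wigner--Seitz Cells}\label{sec:cells}
The quantities \(P\), \(N\) and \(J\) are unchanged when \(\Omega\) is replaced by its complement and \(\rho\) by \(1-\rho\). We therefore assume \(\rho\leq1/2\) and write
\[
	\xi=\frac{1-\rho}{\rho}\geq1 .
\]
The arithmetic-geometric mean inequality gives
\begin{equation}\label{eq:amgm}
	\frac{\cE(\Omega)}{\abs{K}}\geq3\left(\frac\pi2\,\frac{P(\Omega)^2N(\Omega)}{\abs{K}^3}\right)^{1/3}.
\end{equation}
The right-hand side is invariant under simultaneous dilations of \(K\) and \(\Omega\), and equality holds after a suitable dilation. Thus Theorem~\ref{thm:main}(i) is equivalent to
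\begin{equation}\label{eq:goal}
	P(\Omega)^2N(\Omega)\geq J(\rho)\abs{K}^3 .
\end{equation}

Consider the shell between the unit sphere and the concentric sphere of radius \(s\neq1\). Give it unit charge density and the radial field that vanishes at radius \(s\). Per unit area of the unit sphere, its volume is \(\ell=\abs{1-s^3}/3\) and the integral of the squared field is
\begin{equation}\label{eq:shell}
	\abs{\int_s^1\frac{(r^3-s^3)^2}{9r^2}\,dr}=\ell^3\,\Theta(s).
\end{equation}
The substitution \(r^3=1-(1-s^3)x\) shows that
\begin{equation}\label{eq:tau}
	\Theta(s)=\tau(z):=\int_0^1\frac{(1-x)^2}{(1-\frac32zx)^{4/3}}\,dx,
	\qquad z=\frac23(1-s^3)\leq\frac23 .
\end{equation}
Here \(z\) is the product of \(\ell\) and the mean curvature \(\pm2\) of the unit sphere as a boundary of the shell.

\begin{lemma}\label{lem:tau}
	The function \(\tau\) is \(C^1\) on \((-\infty,2/3]\), with \(\tau(2/3)=3/5\) and \(\tau'(2/3)=9/5\). For \(z<2/3\) it is smooth and \(\tau,\tau',\tau''>0\). Moreover,
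	\begin{gather}
		(3-2z)\tau+z\bigl(1-\tfrac32z\bigr)\tau'=1,\label{eq:ode}\\
		\tau\geq(1-z)\tau'.\label{eq:tau_ineq}
	\end{gather}
\end{lemma}
\begin{proof}
	Regularity and positivity follow from the integral in \eqref{eq:tau}. Differentiating \eqref{eq:Theta} and using \(dz/ds=-2s^2\) gives
	\begin{equation}\label{eq:tau_prime}
		\tau'(z)=\frac9{10}\,\frac{2+8s+5s^2}{(1+s+s^2)^4}.
	\end{equation}
	With this formula, \eqref{eq:ode} becomes the polynomial identity
	\[
		(5+4s^3)(1+3s+6s^2+5s^3)+3s^3(1-s)(2+8s+5s^2)=5(1+s+s^2)^3,
	\]
	and
	\[
		\tau-(1-z)\tau'=\frac9{10}\,\frac{s^2(5+8s+2s^2)}{(1+s+s^2)^4}\geq0 .\qedhere
	\]
\end{proof}

We can now describe the minimum in \eqref{eq:J}.
\begin{lemma}\label{lem:cell}
	Let \(F_\xi(z)=\tau(z)+\xi\tau(-\xi z)\) and \(m(\xi)=\min_{0\leq z\leq2/3}F_\xi(z)\). Then
	\begin{equation}\label{eq:Jm}
		J(\rho)=\rho^3(1-\rho)^2m(\xi).
	\end{equation}
	If \(\rho_0\leq\rho\leq1/2\), the minimizing \(z\) satisfies
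	\begin{equation}\label{eq:balance}
		\rho^2\tau'(z)=(1-\rho)^2\tau'(-\xi z).
	\end{equation}
	The minimizer is \(z=2/3\) if and only if \(\rho\leq\rho_0\), and in that case
	\begin{equation}\label{eq:Jlow}
		J(\rho)=\frac95\rho^3B(\rho),\qquad B(\rho):=2-3\rho^{1/3}+\rho .
	\end{equation}
\end{lemma}
\begin{proof}
	If \(z=\frac23(1-a^3)\), the constraint in \eqref{eq:J} reads \(\frac23(1-b^3)=-\xi z\). The function \(F_\xi\) is strictly convex and \(F_\xi'(0)=(1-\xi^2)\tau'(0)\leq0\). Hence negative \(z\) may be discarded, which proves \eqref{eq:Jm}. At \(z=2/3\) we have \(a=0\) and \(b=1/y\) with \(y=\rho^{1/3}\). From \eqref{eq:Theta} and \eqref{eq:tau_prime},
	\begin{equation}\label{eq:endpoint}
		F_\xi(2/3)=\frac95\,\frac{B(\rho)}{(1-\rho)^2},\qquad
		F_\xi'(2/3)=\frac{27}{10}\,\frac{5y^2+2y-1}{(1+y+y^2)^2}.
	\end{equation}
	The last expression has the sign of \(\rho-\rho_0\). Since \eqref{eq:balance} is the equation \(F_\xi'(z)=0\), the remaining claims follow.
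\end{proof}

In particular, \(J\) is continuous. A hollow cell is not convex, but thin sectors of it can be approximated by convex sets.
\begin{proposition}\label{prop:sharp}
	For every \(\varepsilon>0\) there are a convex container \(K\) and a set \(\Omega\subset K\) of density \(\rho\) with \(P(\Omega)^2N(\Omega)\leq(1+\varepsilon^2)J(\rho)\abs{K}^3\).
\end{proposition}
\begin{proof}
	For \(\rho=1/2\), the lower half of the unit cube has \(P^2N=1/48=J(1/2)\). For \(\rho<1/2\) we have \(F_\xi'(0)<0\), so the minimizer in \eqref{eq:J} satisfies \(a<1<b\). Let
	\[
		K=\{x=(x',r)\in\R^2\times(a,b):\abs{x'}<\varepsilon r\},\qquad\Omega=K\cap\{r<1\}.
	\]
	Then \(\Omega\) has density \(\rho\) and perimeter \(P=\pi\varepsilon^2\). Set \(Q(r)=(1-\rho)(r^3-a^3)/3\) for \(r\leq1\) and \(Q(r)=\rho(b^3-r^3)/3\) for \(r\geq1\). The continuous field \(Q(r)x/r^3\) has divergence \(1_\Omega-\rho\) and no flux through \(\partial K\). Among such fields \(-\nabla v\) has the least \(L^2\) norm. Hence, by \eqref{eq:shell},
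	\[
		\frac{N(\Omega)}{(1+\varepsilon^2)P}\leq\int_a^b\frac{Q(r)^2}{r^2}\,dr
		=(1-\rho)^2\ell_1^3\,\Theta(a)+\rho^2\ell_2^3\,\Theta(b),
	\]
	where \(\ell_1=\rho\abs{K}/P\) and \(\ell_2=(1-\rho)\abs{K}/P\). The right-hand side equals \(J(\rho)\abs{K}^3/P^3\).
\end{proof}

\section{Torsion Inequalities}\label{sec:torsion}
In this section and the next, \(K\) is a closed manifold with \(\Ric\geq0\). Let \(U\subset K\) be an open set with nonempty \(C^{3,\alpha}\) boundary. Let \(H\) be the sum of the principal curvatures of \(\partial U\), so that \(H=2\) for the Euclidean unit ball. The torsion function of \(U\) solves
\[
	-\Delta w=1\quad\text{in }U,\qquad w=0\quad\text{on }\partial U .
\]
It is positive and smooth in \(U\), it belongs to \(C^3(\overline U)\), and \(\nabla w\neq0\) on \(\partial U\) by Hopf's lemma. Note that \(\int_{\partial U}\abs{\nabla w}=\abs{U}\). Define
\[
	T(U)=\int_Uw=\int_U\abs{\nabla w}^2,\qquad Z(U)=\int_{\partial U}H\abs{\nabla w}.
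\]
The first estimate is a variant of Weinberger's argument \cite{Weinberger}.
\begin{lemma}\label{lem:Z}
	We have \(Z(U)\leq\frac23P(U)\).
\end{lemma}
\begin{proof}
	Let \(S=(\abs{\nabla w}^2+\frac23w)^{1/2}>0\), and let \(M\) be the traceless part of \(\nabla^2w\). Then \(S\nabla S=M\nabla w\), and Bochner's formula gives \(\Delta(S^2)\geq2\abs{M}^2\). Therefore
	\[
		S\Delta S\geq\abs{M}^2-S^{-2}\abs{M\nabla w}^2\geq0 .
	\]
	On \(\partial U\), with outer normal \(\nu\), we have \(\nabla^2w(\nu,\nu)=H\abs{\nabla w}-1\). Thus \(\partial_\nu S=-M(\nu,\nu)=\frac23-H\abs{\nabla w}\), and the divergence theorem gives the claim.
\end{proof}

The next inequality is the core of the paper.
\begin{proposition}\label{prop:torsion}
	For all \(\ell>0\) and \(z\leq2/3\),
	\begin{equation}\label{eq:torsion}
		T(U)\geq\ell^2\tau(z)\bigl(3\abs{U}-2\ell P(U)\bigr)+\ell^3\tau'(z)\bigl(Z(U)-zP(U)\bigr).
	\end{equation}
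\end{proposition}
\begin{remark}
	The choice \(\ell=\abs{U}/P(U)\) and \(z=Z(U)/P(U)\) gives
	\[
		T(U)\geq\frac{\abs{U}^3}{P(U)^2}\,\tau\!\left(\frac{Z(U)}{P(U)}\right),
	\]
	which compares \(U\) with a shell as in \eqref{eq:shell}. Its closest predecessors are P\'olya's bound \(T\geq\abs{U}^3/(3P^2)\) for convex planar sets \cite{Polya} and the comparison of planar domains with annuli by Payne and Weinberger \cite{PW}. Here nothing is assumed about the shape or the topology of \(U\). Our use of Bochner's formula on level sets is in the spirit of Agostiniani and Mazzieri \cite{AM}.
\end{remark}

On the set where \(\nabla w\neq0\), write
\[
	q=\abs{\nabla w},\qquad n=-\nabla w/q,\qquad k=\Div n .
\]
Thus \(k\) is the mean curvature of the level sets of \(w\). We also use \((t,q,k)\) as independent variables, with \(t\) standing for the value of \(w\), and define the vector field
\begin{equation}\label{eq:V}
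	\cV=-q\,\partial_t+(1-kq)\,\partial_q-\tfrac12k^2\,\partial_k .
\end{equation}
\begin{lemma}\label{lem:bochner}
	Let \(\Phi(t,q,k)=W(t,q)+G(t,q)k\), where \(W\) and \(G\) are smooth for \(t\geq0\), \(q>0\), and \(G\geq0\), \(\partial_qG\geq0\). Then the field
	\[
		Y=W(w,q)\,n+G(w,q)\,(kn-\nabla_nn)
	\]
	satisfies \(\Div Y\leq(\cV\Phi+k\Phi)(w,q,k)\) on \(\{q>0\}\).
\end{lemma}
\begin{proof}
	We have \(\partial_nw=-q\), and \(\Div(qn)=1\) gives \(\partial_nq=1-kq\). Since \(qn\) is a gradient, \(\nabla_nn=\nabla^\top q/q\), where \(\nabla^\top\) is the gradient along the level set. If \(A\) is the second fundamental form of the level set, then \(\abs{A}^2\geq k^2/2\) and
	\[
		\Div(kn-\nabla_nn)=k^2-\abs{A}^2-\Ric(n,n)\leq\tfrac12k^2 .
	\]
	Consequently,
	\[
		\Div Y\leq\cV W+kW+k\,\cV G+\tfrac12k^2G-\frac{\partial_qG}{q}\abs{\nabla^\top q}^2 .
	\]
	The first four terms add up to \(\cV\Phi+k\Phi\).
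\end{proof}

We need a function \(\Phi\) for which nothing is lost on the shell with parameters \(\ell\) and \(z\). We prescribe it to first order on that shell and extend it by scaling.
\begin{lemma}\label{lem:calibration}
	Let \(\ell>0\) and \(z<2/3\). There are a function \(\Phi=W+Gk\) as in Lemma~\ref{lem:bochner} and a function \(\Psi\in C^1([0,\infty))\) with \(\Psi(0)=3\ell^2\tau(z)\) such that, for all \(t\geq0\), \(q>0\) and \(k\in\R\),
	\begin{gather}
		\cV\Phi+k\Phi\leq\Lambda(t,q):=t-\Psi(t)+q^2\Psi'(t),\label{eq:bulk}\\
		\Phi(0,q,k)=-2\ell^3\tau(z)+\ell^3\tau'(z)(kq-z).\label{eq:boundary}
	\end{gather}
	Moreover, \(W=O(q)\) and \(G=O(q^4)\) as \(q\to0\), locally uniformly in \(t>0\).
\end{lemma}
\begin{proof}
	\emph{Step 1: the shell.} For \(0\leq x<1\) let \(r(x)=(1-\frac32zx)^{1/3}\), and consider the curve \(\Gamma\) given by
	\[
		t=\ell^2\int_0^x\frac{1-x'}{r(x')^4}\,dx',\qquad q=\frac{\ell(1-x)}{r^2},\qquad k=\frac{z}{\ell r}.
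	\]
	Differentiation shows that \(\cV\) is tangent to \(\Gamma\), with \(\cV=-(r^2/\ell)\,d/dx\). On \(\Gamma\) we have \(1-\frac32kq=(1-\frac32z)/r^3>0\), so \(kq<2/3\). We may therefore parametrize \(\Gamma\) as \((t,q_0(t),k_0(t))\) for \(0\leq t<t_*\), where
	\[
		q_0'=-\frac{1-k_0q_0}{q_0}<0,\qquad q_0(0)=\ell,\qquad k_0(0)=\frac z\ell .
	\]
	The number \(t_*\) is finite, \(k_0\) is bounded, and \(q_0(t)\to0\) as \(t\to t_*\). We set \(q_0(t)=0\) for \(t\geq t_*\).

	On \(\{kq<2/3\}\) define \(\Phi_0=qt+q^3\tau(kq)\). Using \eqref{eq:ode} we find
	\begin{equation}\label{eq:Phi0}
		(\cV+k)q=1,\qquad(\cV+k)\Phi_0=t .
	\end{equation}

	\emph{Step 2: the function \(\Psi\).} Let \(u(t)=3t+3q_0^2\tau(k_0q_0)\) for \(t<t_*\) and \(u(t)=3t\) for \(t\geq t_*\). This function is continuous. On \(\Gamma\) we have \(3\Phi_0=qu\), so \eqref{eq:Phi0} gives
	\begin{equation}\label{eq:u}
		u-3t=q_0^2\,u' .
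	\end{equation}
	Hence \(u'=3\tau(k_0q_0)\) for \(t<t_*\). Thus \eqref{eq:u} and \(u'>0\) hold for all \(t\neq t_*\). Define \(\Psi(t)=\int_0^1u(s^2t)\,ds\). Then \(\Psi\) is \(C^1\), it is smooth away from \(t_*\), and
	\begin{equation}\label{eq:Psi}
		2t\Psi'+\Psi=u,\qquad\Psi(0)=3\ell^2\tau(z).
	\end{equation}
	Set \(\Phi_1=\Phi_0-q\Psi(t)\). Let \(\cS=2t\partial_t+q\partial_q-k\partial_k\) be the generator of the scaling \((t,q,k)\mapsto(R^2t,Rq,k/R)\). By \eqref{eq:Phi0} and \eqref{eq:Psi},
	\begin{equation}\label{eq:Phi1}
		(\cV+k)\Phi_1=\Lambda,\qquad\cS\Phi_1=3\Phi_0-qu .
	\end{equation}
	In particular, \(\cS\Phi_1=0\) on \(\Gamma\).

	\emph{Step 3: the function \(\Phi\).} The map \(\theta\mapsto\theta/q_0(\theta)^2\) has positive derivative and sends \([0,t_*)\) onto \([0,\infty)\). Every pair with \(t\geq0\) and \(q>0\) therefore has a unique representation
	\begin{equation}\label{eq:coordinates}
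		(t,q)=\bigl(R^2\theta,Rq_0(\theta)\bigr),\qquad R>0,\quad0\leq\theta<t_* .
	\end{equation}
	The functions \(R\) and \(\theta\) are smooth, and \(\partial_q\theta\leq0\). With \(q_0\) and \(k_0\) evaluated at \(\theta\), define
	\[
		\Phi(t,q,k)=\Phi_1(\theta,q_0,k_0)+(\partial_k\Phi_1)(\theta,q_0,k_0)\,(Rk-k_0).
	\]
	This function is affine in \(k\) and invariant under the scaling. At \(t=0\) we have \(\theta=0\) and \(R=q/\ell\), which gives \eqref{eq:boundary}. The coefficient of \(k\) is
	\[
		G=q\,g(\theta),\qquad g=q_0^3\,\tau'(k_0q_0)>0 .
	\]
	By the derivative of \eqref{eq:ode} and by \eqref{eq:tau_ineq}, with \(\zeta=kq\),
	\[
		\cV\bigl(q^3\tau'(\zeta)\bigr)=q^2\bigl[2\tau(\zeta)-(1-2\zeta)\tau'(\zeta)\bigr]\geq q^2\tau'(\zeta)>0 .
	\]
	Since \(\cV=-q_0\,d/dt\) along \(\Gamma\), this means \(g'<0\). Consequently,
	\begin{equation}\label{eq:Gq}
		q\,\partial_qG\geq G>0 .
	\end{equation}
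	If \(q\to0\) with \(t\) in a compact subset of \((0,\infty)\), then \(\theta\to t_*\), and \(R\) stays bounded above and away from zero. Thus \(q_0(\theta)=O(q)\), which gives \(W=O(q)\) and \(G=O(q^4)\).

	\emph{Step 4: maximization in \(k\).} Let \(h=(\cV+k)\Phi\) and \(f=\Phi-\Phi_1\). On \(\Gamma\) we have \(f=\partial_kf=0\) by construction, \(\cV f=0\) by tangency, and \(\cS f=0\) by \eqref{eq:Phi1}. The fields \(\partial_k\), \(\cV\), \(\cS\) are linearly independent on \(\Gamma\), because \(q^2+2t(1-kq)>0\) there. So all first derivatives of \(f\) vanish on \(\Gamma\). Now
	\[
		h-\Lambda=(\cV+k)f,\qquad\partial_kh=\cV(\partial_kf)-q\,\partial_qf+f ,
	\]
	and \(\cV(\partial_kf)=0\) on \(\Gamma\), again by tangency. Therefore \(h=\Lambda\) and \(\partial_kh=0\) on \(\Gamma\).

	The function \(h\) is a quadratic polynomial in \(k\). Its leading coefficient \(G/2-q\,\partial_qG\) is negative by \eqref{eq:Gq}. Hence \(h(\theta,q_0(\theta),k)\leq\Lambda(\theta,q_0(\theta))\) for every \(k\). Since \(h\) is homogeneous of degree \(-1\) under the scaling, we obtain in the coordinates \eqref{eq:coordinates}
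	\begin{equation}\label{eq:h}
		h(t,q,k)\leq R^{-1}\Lambda\bigl(\theta,q_0(\theta)\bigr).
	\end{equation}

	\emph{Step 5: minimization in \(R\).} Fix \(\theta\) and consider the continuous function \(R\mapsto R\,\Lambda(R^2\theta,Rq_0(\theta))\). By \eqref{eq:Psi} and \eqref{eq:u}, its derivative at \(t=R^2\theta\neq t_*\) equals
	\[
		3t-u(t)+R^2q_0(\theta)^2u'(t)=u'(t)\bigl[R^2q_0(\theta)^2-q_0(R^2\theta)^2\bigr].
	\]
	As \(q_0\) is nonincreasing, this has the sign of \(R-1\). The minimum is thus attained at \(R=1\), that is, \(R^{-1}\Lambda(\theta,q_0(\theta))\leq\Lambda(t,q)\). Together with \eqref{eq:h} this proves \eqref{eq:bulk}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
	By continuity we may assume \(z<2/3\). Take \(\Phi\) and \(\Psi\) from Lemma~\ref{lem:calibration} and \(Y\) from Lemma~\ref{lem:bochner}, so that \(\Div Y\leq\Lambda(w,q)\) on \(\{q>0\}\).

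	The set \(\{q=0\}\) is a compact subset of \(U\). It has measure zero, since \(\nabla^2w=0\) almost everywhere on it while \(\Delta w=-1\). Near this set \(\abs{\nabla n}\leq C/q\), and hence \(\abs{Y}\leq Cq\). Choose a smooth \(\chi:\R\to[0,1]\) with \(\chi=0\) on \((-\infty,1]\) and \(\chi=1\) on \([2,\infty)\). Since \(q\) is Lipschitz, the divergence theorem for \(\chi(q/\varepsilon)Y\) gives, for small \(\varepsilon\),
	\[
		\int_{\partial U}Y\cdot\nu\leq\int_U\chi(q/\varepsilon)\,\Lambda(w,q)+C\abs{\{\varepsilon<q<2\varepsilon\}} .
	\]
	The last term tends to zero with \(\varepsilon\). On \(\partial U\) we have \(n=\nu\) and \(k=H\), so \(Y\cdot\nu=\Phi(0,q,H)\). Also \(\Lambda(w,q)=w+\Div(\Psi(w)\nabla w)\). Therefore
	\[
		\int_{\partial U}\Phi(0,q,H)\leq T(U)-\Psi(0)\abs{U},
	\]
	which is \eqref{eq:torsion} by \eqref{eq:boundary}.
\end{proof}

\section{Control of the Coulomb Energy}\label{sec:coulomb}
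We rescale the closed manifold \(K\) so that \(\abs{K}=1\). For \(\gamma>0\), the functional \(P+\frac\gamma2N\) has a minimizer at each fixed volume by the direct method. We use the standard regularity of such minimizers. The potential \(v\) is bounded in \(C^{1,\alpha}\) uniformly in \(\Omega\), so \(N\) is Lipschitz with respect to the measure of the symmetric difference. A minimizer is therefore an almost minimizer of the perimeter, and in dimension three its boundary is of class \(C^{1,\alpha}\). It satisfies
\begin{equation}\label{eq:EL}
	H+\gamma v=\mu\quad\text{on }\partial\Omega
\end{equation}
for a constant \(\mu\), and Schauder estimates show that \(\partial\Omega\) is of class \(C^{3,\alpha}\). See \cite{Maggi,ST}, and \cite{Morgan} for the regularity theory on manifolds.

For such a minimizer write
\[
	\Omega_1=\Omega,\qquad\Omega_2=K\setminus\overline\Omega,\qquad f_1=1-\rho,\qquad f_2=\rho .
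\]
Let \(w_i\) be the torsion function of \(\Omega_i\), extended by zero, and abbreviate \(T_i=T(\Omega_i)\), \(Z_i=Z(\Omega_i)\), \(P=P(\Omega)\) and \(N=N(\Omega)\). Chodosh and Gianocca \cite{CG} integrate the Euler--Lagrange equation against the flux of the capacitary potential. We follow this idea with the fluxes of \(w_1\) and \(w_2\).
\begin{lemma}\label{lem:identities}
	Let \(T_*=f_1^2T_1+f_2^2T_2\). Then \(N\geq T_*\) and
	\begin{gather}
		\mu\rho=\gamma N-\gamma f_1T_1+Z_1,\label{eq:one_phase}\\
		f_1Z_1+f_2Z_2=-\gamma(N-T_*).\label{eq:two_phase}
	\end{gather}
\end{lemma}
\begin{proof}
	For \(\varphi=f_1w_1-f_2w_2\) we have \(\int\nabla v\cdot\nabla\varphi=\int\abs{\nabla\varphi}^2=T_*\). Hence \(N-T_*=\int\abs{\nabla(v-\varphi)}^2\geq0\). Since \(v\) has mean zero, Green's formula gives
	\[
		N=\int_{\Omega_1}v=f_1T_1+\int_{\partial\Omega}v\abs{\nabla w_1},\qquad
		N=-\int_{\Omega_2}v=f_2T_2-\int_{\partial\Omega}v\abs{\nabla w_2}.
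	\]
	We insert \eqref{eq:EL} and note that \(\partial\Omega_2\) has mean curvature \(-H\). This yields
	\[
		\gamma N=\gamma f_1T_1+\mu\rho-Z_1,\qquad\gamma N=\gamma f_2T_2-\mu(1-\rho)-Z_2 .
	\]
	The first identity is \eqref{eq:one_phase}. Adding the two with weights \(f_1\) and \(f_2\) gives \eqref{eq:two_phase}.
\end{proof}

We treat the two regimes of Lemma~\ref{lem:cell} separately. In the first, the optimality condition \eqref{eq:balance} makes the curvature terms of the two phases combine into \eqref{eq:two_phase}.
\begin{lemma}\label{lem:high}
	Let \(\rho_0\leq\rho\leq1/2\) and \(p>0\). Every \(\Omega\subset K\) with \(\abs{\Omega}=\rho\) satisfies
	\begin{equation}\label{eq:linear}
		P(\Omega)+\frac{p^3}{2J(\rho)}N(\Omega)\geq\frac32p .
	\end{equation}
\end{lemma}
\begin{proof}
	Let \(J=J(\rho)\) and \(\gamma=p^3/J\). We may assume that \(\Omega\) minimizes the left-hand side. With \(z\) from \eqref{eq:balance}, set
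	\[
		z_1=z,\quad z_2=-\xi z,\quad\ell_i=\abs{\Omega_i}/p,\quad\tau_i=\tau(z_i),\quad\tau_i'=\tau'(z_i).
	\]
	Then \(f_1z_1+f_2z_2=0\), \(f_i\ell_i=\rho(1-\rho)/p\), and \(J=\rho^2(1-\rho)^2(\rho\tau_1+(1-\rho)\tau_2)\). By \eqref{eq:balance}, the number \(c=\abs{\Omega_i}^2\tau_i'\) does not depend on \(i\). Hence
	\[
		f_i^2\ell_i^3\tau_i'=\kappa f_i,\qquad\kappa:=\rho(1-\rho)c/p^3 .
	\]
	We apply Proposition~\ref{prop:torsion} to \(\Omega_i\) with parameters \(\ell_i\) and \(z_i\), multiply by \(f_i^2\), and add. Using \eqref{eq:two_phase} we obtain
	\begin{equation}\label{eq:sum}
		T_*\geq\frac{J}{p^3}(3p-2P)+\kappa(f_1Z_1+f_2Z_2)=\frac{3p-2P}{\gamma}-\kappa\gamma(N-T_*).
	\end{equation}
	By \eqref{eq:tau_ineq},
	\[
		\frac1{\kappa\gamma}=\frac{J}{\rho(1-\rho)c}=f_1\frac{\tau_1}{\tau_1'}+f_2\frac{\tau_2}{\tau_2'}\geq f_1(1-z_1)+f_2(1-z_2)=1 .
	\]
	Since \(N\geq T_*\), we may replace \(\kappa\gamma\) by \(1\) in \eqref{eq:sum}. This gives \(\gamma N\geq3p-2P\), which is \eqref{eq:linear}.
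\end{proof}

Below \(\rho_0\) we let the density vary and show that a violation of \eqref{eq:linear} would persist up to \(\rho_0\).
\begin{lemma}\label{lem:low}
	Inequality \eqref{eq:linear} also holds for \(0<\rho<\rho_0\) and all \(p>0\).
\end{lemma}
\begin{proof}
	Suppose that it fails for some \(\rho_1<\rho_0\) and \(p_1>0\). For \(\rho\in[\rho_1,\rho_0]\) set \(p(\rho)=p_1(\rho/\rho_1)^{2/3}\) and \(\gamma(\rho)=p(\rho)^3/J(\rho)\). Let \(\Omega\) minimize
	\[
		\cF(\Omega)=P(\Omega)+\tfrac12\gamma(\abs{\Omega})N(\Omega)-\tfrac32p(\abs{\Omega})
	\]
	among all sets with \(\rho_1\leq\abs{\Omega}\leq\rho_0\). Then \(\cF(\Omega)<0\), so \(\rho:=\abs{\Omega}<\rho_0\) by Lemma~\ref{lem:high}. The set \(\Omega\) is also a minimizer at its own volume. Thus \eqref{eq:EL} and Lemma~\ref{lem:identities} apply with \(\gamma=\gamma(\rho)\).

	Deform \(\Omega\) along a smooth vector field with outward flux \(1\). The change of the background does not contribute to the first variation of \(N\), because \(v\) has mean zero. By minimality and \eqref{eq:EL}, \(\mu+\frac12\gamma'N-\frac32p'\geq0\). Multiplying by \(\rho\) and using \eqref{eq:one_phase}, we find
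	\begin{equation}\label{eq:variation}
		0\leq\Bigl(2+\frac{\rho\gamma'}{\gamma}\Bigr)\frac\gamma2N+Z_1-\gamma f_1T_1-p .
	\end{equation}
	Let \(y=\rho^{1/3}\) and \(\lambda=(1-\rho)/B(\rho)\). Since \(y<1/3\), we have \(0<\lambda<1\). By \eqref{eq:Jlow}, \(\gamma\) is a constant multiple of \(1/(\rho B)\), and therefore
	\[
		2+\frac{\rho\gamma'}{\gamma}=\frac{2(1-y)}{B(\rho)}=\frac23(1+\lambda).
	\]
	Proposition~\ref{prop:torsion} with \(z=2/3\) and \(\ell=\rho/p\) gives \(\gamma f_1T_1\geq\lambda(p-\frac43P+Z_1)\). Combining this with Lemma~\ref{lem:Z},
	\[
		Z_1-\gamma f_1T_1\leq(1-\lambda)Z_1+\frac43\lambda P-\lambda p\leq\frac23(1+\lambda)P-\lambda p .
	\]
	Inserting the last two displays into \eqref{eq:variation} yields \(0\leq\frac23(1+\lambda)\cF(\Omega)\), a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
Two more ingredients are needed. The first passes from closed manifolds to convex containers, and the second compares the classical pasta shapes with the optimal cell. We use them first and prove them in Subsections~\ref{subsec:convex} and~\ref{subsec:trial}.
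\begin{lemma}\label{lem:convex}
	If \eqref{eq:goal} holds at all densities in every closed connected three-manifold with \(\Ric\geq0\), then it holds in every convex container.
\end{lemma}
\begin{lemma}\label{lem:trial}
	For \(0<\rho\leq1/2\) we have \(e(\rho)^3\leq1.076\,\ecell(\rho)^3\).
\end{lemma}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Let \(K\) be a closed manifold, rescaled to unit volume, and let \(\Omega\subset K\) have density \(\rho\leq1/2\). By Lemmas~\ref{lem:high} and~\ref{lem:low} we may take \(p=P(\Omega)\) in \eqref{eq:linear}. This gives \(P(\Omega)^2N(\Omega)\geq J(\rho)\), which is \eqref{eq:goal}. Passing to complements covers \(\rho>1/2\), and Lemma~\ref{lem:convex} covers convex containers. Now (i) follows from \eqref{eq:amgm}.

	Part (ii) follows from Proposition~\ref{prop:sharp}, after a dilation that gives equality in \eqref{eq:amgm}. The lower bound in (iii) is (i) for flat tori. The upper bound follows from Lemma~\ref{lem:trial}, since \(1.076<1.025^3\).
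\end{proof}

\subsection{Proof of Lemma~\ref{lem:convex}}\label{subsec:convex}
\begin{proof}
	We approximate two copies of \(K\), glued along their boundaries, by smooth convex hypersurfaces in \(\R^4\). The functional \(N\) is continuous under \(L^1\) convergence of sets, and \(J\) is continuous. By approximation in volume and relative perimeter \cite[Lemma~1]{Modica}, we may therefore assume \(\Omega=E\cap K\), where \(E\subset\R^3\) is smooth and \(\cH^2(\partial E\cap\partial K)=0\).

	Assume \(0\in K\). Choose smooth open convex sets with \(K\subset K_j\subset(1+1/j)K\) whose boundaries are transversal to \(\partial E\). Let \(d_j\) be the signed distance to \(\partial K_j\), negative inside; it is a convex function. Fix a smooth closed convex set \(C\subset(-\infty,1]\times[-1,1]\) that contains \((-\infty,0]\times[-1,1]\). For \(\varepsilon_j>0\) let
	\[
		M_j=\partial\bigl\{(x,h)\in\R^3\times\R:(d_j(x),h)\in\varepsilon_jC\bigr\}.
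	\]
	This is a smooth closed convex hypersurface, so it has \(\Ric\geq0\). It consists of the two faces \(K_j\times\{\pm\varepsilon_j\}\) and a rim. Let \(\Omega_j\) be the set of \((x,h)\in M_j\) such that the point of \(\overline{K_j}\) nearest to \(x\) lies in \(E\). For fixed \(j\), the volume of the rim and the area of \(\partial\Omega_j\) in the rim are \(O(\varepsilon_j)\). If \(\varepsilon_j\to0\) fast enough, then
	\[
		\abs{M_j}\to2\abs{K},\qquad\rho_j:=\abs{\Omega_j}/\abs{M_j}\to\rho,\qquad P(\Omega_j)\to2P(\Omega).
	\]

	Write \(1_{\Omega_j}-\rho_j=g_j+r_j\), where \(g_j\) equals \(1_\Omega-\rho\) on the two copies of \(K\) and vanishes elsewhere. Then \(\|r_j\|_2\to0\). Let \(v_j\) be the potential of \(\Omega_j\). A closed manifold with \(\Ric\geq0\) and diameter \(d\) has spectral gap at least \(\pi^2/(4d^2)\) \cite{LY}. Hence \(\|v_j\|_2\leq C_0N(\Omega_j)^{1/2}\) with \(C_0\) independent of \(j\). On each copy of \(K\) we have \(\int v_jg_j=\int\nabla v_j\cdot\nabla v\). The Cauchy--Schwarz inequality now gives
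	\[
		N(\Omega_j)=\int_{M_j}v_j(g_j+r_j)\leq\bigl((2N(\Omega))^{1/2}+C_0\|r_j\|_2\bigr)N(\Omega_j)^{1/2}.
	\]
	Thus \(\limsup N(\Omega_j)\leq2N(\Omega)\), and \eqref{eq:goal} for \(\Omega_j\subset M_j\) passes to the limit.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:trial}}\label{subsec:trial}
\begin{proof}
	Every lattice-periodic set bounds \(e(\rho)\) from above by its energy per volume. Indeed, an arbitrarily small linear distortion makes it periodic with respect to a cubic lattice, and the energy depends continuously on the distortion. By \eqref{eq:amgm} and \eqref{eq:Jm}, it suffices to find for each \(\xi\geq1\) a set of density \(\rho\) in a flat torus \(K\) with
	\begin{equation}\label{eq:ratio}
		\frac{P^2N}{\rho^3(1-\rho)^2\abs{K}^3}\leq1.076\,m(\xi).
	\end{equation}

	\emph{Step 1: the three shapes.} Denote the left-hand side of \eqref{eq:ratio} by \(m_1\) for slabs, by \(m_2\) for round rods on a triangular lattice, and by \(m_3\) for balls on a body-centered cubic lattice. For \(\rho\leq1/2\) the rods and the balls are disjoint. A one-dimensional integration gives \(m_1=(1+\xi)/3\).

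	For the balls, the Green function of mean zero is \((4\pi\abs{x})^{-1}+\abs{x}^2/(6\abs{K})\) plus a function that is harmonic away from the other lattice points. The value of this function at the origin is \(-M/(2\pi R_c)\), where \(\abs{K}=4\pi R_c^3/3\) and \(M=0.89592\ldots\) is the Madelung constant \cite{CM}. The mean value property gives
	\[
		\frac{P^2N}{\abs{K}^3}=\frac95\rho^3\Bigl(2-\frac{10}3M\rho^{1/3}+\rho\Bigr).
	\]
	For the rods we use the planar lattice of spacing \(1\). The Green function is \(-(2\pi)^{-1}\log\abs{x}+\abs{x}^2/(2\sqrt3)\) plus a harmonic function. By Kronecker's limit formula \cite{Siegel}, the latter equals \(-(2\pi)^{-1}\log(2\pi\eta^2)\) at the origin, where \(\eta=0.80057\ldots\) is the modulus of Dedekind's function at \(e^{i\pi/3}\). The same computation gives
	\[
		\frac{P^2N}{\abs{K}^3}=\rho^3\Bigl(\log\frac1\rho+\rho+\frac12-\log\bigl(2\sqrt3\,\pi\eta^4\bigr)\Bigr).
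	\]
	Using \eqref{eq:endpoint} and \(\log(2\sqrt3\,\pi\eta^4)>1.497\), we arrive at
	\begin{gather}
		m_2\leq\phi(\xi)+0.003\,(1+\xi^{-1})^2,\qquad\phi(\xi):=\frac{\log(1/\rho)-1+\rho}{(1-\rho)^2},\label{eq:m2}\\
		m_3\leq\overline m_3(\xi):=F_\xi(2/3)+0.025\,\rho^{1/3}(1-\rho)^{-2}.\label{eq:m3}
	\end{gather}

	\emph{Step 2: concavity.} If \(h\) is positive, continuous and nonincreasing, then
	\begin{equation}\label{eq:concave}
		\frac{d}{d\xi}\left(\xi\int_0^1(1-x)^2h(\xi x)\,dx\right)=\int_0^12x(1-x)h(\xi x)\,dx
	\end{equation}
	is positive and nonincreasing in \(\xi\). Take \(h(t)=(1+\frac32zt)^{-4/3}\) with \(z\geq0\). It follows that \(F_\xi(z)\), and hence \(m(\xi)\), is increasing and concave in \(\xi\). Formula \eqref{eq:concave} also shows that \(\partial_\xi F_\xi(z)\) decreases in \(z\). Thus \(F_\xi(2/3)-m(\xi)\) is nonincreasing in \(\xi\), and so is \(\overline m_3/m\). Finally, \(\phi\) is concave, because
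	\[
		\phi(\xi)=\frac12+\xi\int_0^1\frac{(1-x)^2}{1+\xi x}\,dx .
	\]

	\emph{Step 3: three values of \(m\).} For \(0\leq z<2/3\) we have \(F_\xi''(z)\geq\tau''(0)=7/30\) by \eqref{eq:tau}. Therefore \(m(\xi)\geq F_\xi(z)-\frac{15}7F_\xi'(z)^2\). Evaluating \eqref{eq:Theta} and \eqref{eq:tau_prime} with \(z=\frac23(1-a^3)\) gives
	\[
		\begin{array}{c|c|c|c|c}
			\xi & a    & F_\xi(z) & \lvert F_\xi'(z)\rvert & m(\xi)  \\ \hline
			1.8 & 0.81 & >0.8780  & <0.01                  & >0.8777 \\
			2.5 & 0.71 & >1.0080  & <0.01                  & >1.007  \\
			4   & 0.58 & >1.2048  & <0.02                  & >1.203
		\end{array}
	\]
	At these three points, \(1.076\,m\) exceeds \(0.944\), \(1.083\) and \(1.294\), respectively.

	\emph{Step 4: comparison.} Since \(m\) is concave, a convex function lies below \(1.076\,m\) on an interval if it does so at the endpoints. On \([1,1.8]\) we use slabs, for which \(m_1(1)=m(1)\) and \(m_1(1.8)<0.934\).

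	On \([1.8,2.5]\) and \([2.5,4]\) we use rods. In \eqref{eq:m2} we replace \(\phi\) by its tangent at \(\xi=2\) and at \(\xi=3\), respectively, where
	\begin{align*}
		\phi(2) & =\tfrac94\log3-\tfrac32,    & \phi'(2) & =1-\tfrac34\log3,           \\
		\phi(3) & =\tfrac{16}9\log4-\tfrac43, & \phi'(3) & =\tfrac59-\tfrac8{27}\log4 .
	\end{align*}
	This gives convex upper bounds on \(m_2\). The first is below \(0.944\) at \(\xi=1.8\) and below \(1.066\) at \(\xi=2.5\). The second is below \(1.066\) at \(\xi=2.5\) and below \(1.281\) at \(\xi=4\).

	For \(\xi\geq4\) we use balls. Since \(\overline m_3(4)<1.277\) and \(\overline m_3/m\) is nonincreasing, \eqref{eq:ratio} holds in this range as well.
\end{proof}

\end{document}
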